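\documentclass[reqno,oneside,11pt]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exple}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\usepackage[colorlinks]{hyperref}

\begin{document}

\title{Non-rectifiable lines in complex affine three-space}
\author{Claude}
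\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed polynomial embeddings of $\C$ in $\C^3$ up to polynomial
automorphisms. From a nodal plane projection of such an embedding we build
a K\"ahler $6$-form of $\C$ over $\Q$, and we prove that it is invariant
under all automorphisms, tame or not. This form is nonzero for a very
general embedding of degree at least $6$. Hence there are non-rectifiable
lines in $\C^3$, which answers a question of Abhyankar. We also obtain
non-rectifiable embeddings of $\C^{n-2}$ in $\C^n$ for every $n\geq 3$.
\end{abstract}

\maketitle

\section*{Introduction}

We write $\Aut[\C^n]$ for the group of polynomial automorphisms of $\C^n$.
Two closed subvarieties of $\C^n$ are \textbf{equivalent} if they lie in
the same orbit of this group, and a subvariety is \textbf{rectifiable} if
it is equivalent to a linear subspace. By a \textbf{line} we mean the image
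of a closed polynomial embedding $\C\to\C^n$.

In dimension $2$, the group acts on the Bass-Serre tree given by Jung's
theorem. Furter and Lamy \cite{FL} use this tree to show that, among
automorphisms of Jacobian $1$, a short nontrivial element normally
generates the whole group while a long generic one does not. The tree also
accounts for all the lines: by the theorem of Abhyankar, Moh and Suzuki
\cite{AM,Su} every line in $\C^2$ is a fibre of a coordinate, and the
pencils of such fibres form one of the two types of vertices.

In higher dimension no comparable description of the group is known.
Lines in $\C^n$ are nevertheless rectifiable for $n\geq 4$, by results of
Craighero and Jelonek \cite{Cr2,Je}. Abhyankar \cite{Ab} conjectured that
there are non-rectifiable lines in $\C^3$; see also the Embedding Problem
in \cite{Kr}. Some of his candidates were later rectified \cite{Cr1,BR}.
Over $\R$, Shastri \cite{Sh} obtained non-rectifiable lines by realizing
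knots with polynomials. Over $\C$ the topology of the pair gives no
obstruction, since Kaliman \cite{Ka} proved that every line in $\C^3$ is
straightened by a holomorphic automorphism. Non-rectifiable hypersurfaces
$\C^{n-1}\subset\C^n$ have recently been announced for $n\geq 4$ \cite{OA},
but to our knowledge the case of lines in $\C^3$ has remained open.

We now introduce the invariant that settles it. A closed embedding
$\gamma=(P,Q,R)\colon\C\to\C^3$ is called \textbf{regular} if
$t\mapsto(P(t),Q(t))$ is the normalization of a curve $\Gamma\subset\C^2$
whose singular points are ordinary nodes. Nothing is required at infinity.
Let $s_i,s_i'$ be the two parameters of the $i$-th node, for
$1\leq i\leq m$. Consider the \textbf{heights} and the \textbf{cross-ratios}
$$h_i=R(s_i)-R(s_i'),\qquad
c_{ij}=\frac{(s_i-s_j)(s_i'-s_j')}{(s_i-s_j')(s_i'-s_j)}\quad(i\neq j).$$
These are nonzero complex numbers. For $a\in\C^*$ we write $\dlog a=da/a$
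in the space $\Omega^1_{\C/\Q}$ of K\"ahler differentials, and we set
$$w(\gamma)=\sum_{i<j<k}\dlog h_i\wedge\dlog h_j\wedge\dlog h_k\wedge
\dlog c_{ij}\wedge\dlog c_{jk}\wedge\dlog c_{ki}\ \in\ \Omega^6_{\C/\Q}.$$
Each term is symmetric in $i,j,k$, and is unchanged if $s_i$ and $s_i'$
are exchanged.

Our two main results are as follows.

\begin{thm}\label{thm1}
Let $P,Q,R\in\C[t]$ be generic polynomials of degree $N\geq 6$. Then
$(P,Q,R)$ parametrizes a line $L\subset\C^3$ which is not rectifiable.
More generally, $L\times\C^{n-3}$ is not rectifiable in $\C^n$ for any
$n\geq 3$. For fixed $N$ and $n$, these subvarieties form $2^{\aleph_0}$
equivalence classes.
\end{thm}

\begin{thm}\label{thm2}
Let $\gamma_1,\gamma_2$ be regular embeddings with images $L_1,L_2$. If
$L_1\times\C^{n-3}$ and $L_2\times\C^{n-3}$ are equivalent in $\C^n$ for
some $n\geq 3$, then $w(\gamma_1)=w(\gamma_2)$.
\end{thm}

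A family of polynomials of degree $N$ is called \textbf{generic} when all
its coefficients are algebraically independent over $\Q$. Thus
Theorem~\ref{thm1} applies outside a countable union of hypersurfaces of
$\C^{3N+3}$. An explicit case is given in Example~\ref{ex:explicit}.

\begin{exple}
Suppose that $P=t^2$. Then $s_i'=-s_i$ and
$c_{ij}=\big((s_i-s_j)/(s_i+s_j)\big)^2$. The numbers
$c_{ij},c_{jk},c_{ki}$ lie in the field $\Q(s_i/s_k,s_j/s_k)$, so every
term of $w(\gamma)$ vanishes. This agrees with the fact that such a line
is rectifiable (see section~\ref{sec:remaining}).
\end{exple}

\begin{rem}
One motivation for the question is the linearization problem. By a
construction of Asanuma \cite{As}, a non-rectifiable line in $\C^3$ yields
a non-linearizable action of $\C^*$ on $\C^5$.
\end{rem}

The form $w$ should be seen as a coefficient of an Alexander polynomial.
The complement of a real knot has a class in $H^1$, and Milnor \cite{Mi}
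recovered the Alexander polynomial as the torsion of the complex twisted
by this class. The complement of a complex line has a class in $H^3$
instead. We twist the de Rham complex by this class, taking differentials
over $\Q$, and we compute a torsion in two ways. The first uses a pair of
equations of the line, and is visibly invariant under automorphisms. The
second uses the plane projection, and gives $w$. No generators of
$\Aut[\C^n]$ are needed.

Several other ingredients have known counterparts. Torsion twisted by a
$3$-form was studied analytically by Mathai and Wu \cite{MW}. The shape
of $w$ was suggested by the Gauss diagram formula for the Alexander
polynomial \cite{BD} and by the one-loop classes of spaces of long
embeddings \cite{SW}. Using differential forms to show that a very general
object is nontrivial goes back to Mumford \cite{Mu}. Agostini and Kummer
\cite{AK} have defined an algebraic analogue of the writhe for projective
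space curves.

Section~\ref{sec:forms} collects what we need about logarithmic forms. In
section~\ref{sec:proof1} we deduce Theorem~\ref{thm1} from
Theorem~\ref{thm2}, using a condition $(C)$ on the plane projection.
Section~\ref{sec:torsion} defines the torsion, and
section~\ref{sec:proof2} proves Theorem~\ref{thm2}. In
section~\ref{sec:remaining} we list the lines that escape our method.
The annex shows that condition $(C)$ is generic.

\section{Differential forms}\label{sec:forms}

\subsection{Generalities}

Let $K\subset\C$ be a field finitely generated over $\Q$, and set
$\Lambda=\Omega^\bullet_{K/\Q}$. From now on we omit the sign $\wedge$.
The algebra $\Lambda$ embeds in $\Omega^\bullet_{\C/\Q}$, and its ideal
$\Lambda^+$ of forms of positive degree is nilpotent. A product
$da_1\cdots da_r$ is nonzero exactly when $a_1,\dots,a_r$ are algebraically
independent over $\Q$.

\begin{lem}\label{lem:exact}
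If a $\Q$-linear combination of forms $\dlog a_1\cdots\dlog a_r$, with
$a_i\in K^*$, belongs to $d\Lambda$, then it is zero.
\end{lem}

\begin{proof}
Choose a smooth $\Q$-variety $V$ with function field $K$ on which the
$a_i$ are units and the primitive is regular. Our form has logarithmic
poles on any normal crossing compactification of $V_\C$. By
\cite[3.2.13--3.2.14]{De2}, global logarithmic forms inject into the
de Rham cohomology of $V_\C$.
\end{proof}

\begin{defi}
A \textbf{$\Lambda$-complex} is a $\Z/2$-graded right $\Lambda$-module $M$
admitting a homogeneous basis, with an odd additive map $d$ such that
$d^2=0$ and $d(v\lambda)=(dv)\lambda+(-1)^{|v|}v\,d\lambda$. Its
\textbf{reduction} $\overline M=M/M\Lambda^+$ is a complex of $K$-vector
spaces. We say that $M$ is \textbf{perfect} if $H(\overline M)$ is finite
dimensional, and \textbf{acyclic} if $H(\overline M)=0$.
\end{defi}

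\subsection{Logarithmic forms}\label{ss:log}

Let $V$ be a smooth affine $K$-variety and $\Delta\subset V$ a divisor with
normal crossings in the \'etale topology. We denote by $\Omega(V,\Delta)$
the algebra of differential forms on $V$ \emph{over $\Q$} with logarithmic
poles along $\Delta$, and we set $\Omega(V)=\Omega(V,\emptyset)$. The
exact sequence of locally free sheaves
$$0\to\mathcal O_V\otimes_K\Omega^1_{K/\Q}\to\Omega^1_{V/\Q}(\log\Delta)
\to\Omega^1_{V/K}(\log\Delta)\to 0$$
splits because $V$ is affine. So $\Omega(V,\Delta)$ is a $\Lambda$-complex,
and its reduction is the usual logarithmic de Rham complex of $V$ over $K$.
By \cite{Gr} and \cite[II.3, II.6]{De1}, the inclusion of this reduction
in the de Rham complex of $V\setminus\Delta$ over $K$ is a
quasi-isomorphism, and the cohomology is finite dimensional. In particular
$\Omega(V,\Delta)$ is perfect.

Let $Y$ be a component of $\Delta$, with equation $g$ at its generic point.
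Write a logarithmic form as $\alpha=\dlog g\cdot\alpha_1+\alpha_2$, where
$\alpha_1,\alpha_2$ have no pole along $Y$. Its \textbf{residue} and its
\textbf{finite part} are
$$\Res\alpha=\alpha_1|_Y,\qquad
\rho\alpha=\alpha_2|_Y=\Res(\dlog g\cdot\alpha).$$
Both maps are right $\Lambda$-linear. The map $\rho$ depends on $g$, and is
a morphism of algebras commuting with $d$. The map $\Res$ anticommutes
with $d$, and
$\Res(\beta\alpha)=\Res\beta\cdot\rho\alpha
+(-1)^{|\beta|}\rho\beta\cdot\Res\alpha$.
Hence, if $\beta$ is a logarithmic $2$-form and $X$ is an indeterminate,
\begin{equation}\label{eq:exp}
\Res\big(e^{X\beta}\alpha\big)
=e^{X\rho\beta}\big(\Res\alpha+X\Res\beta\cdot\rho\alpha\big).
\end{equation}
The exponentials are finite sums, since forms of large degree vanish.

\subsection{The cylinder}\label{ss:cylinder}

Fix $n\geq 3$ and a regular embedding $\gamma=(P,Q,R)$ with image $L$. Let
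$S=\{s_1,s_1',\dots,s_m,s_m'\}$, with its involution $s\mapsto s'$. We
assume that $K$ contains $S$ and the coefficients of $\gamma$, and we work
over $K$. The first three coordinates of $\A^n$ are called $x,y,z$. Set
$$\LL=L\times\A^{n-3},\qquad\Delta=\Gamma\times\A^{n-2},$$
and let $f(x,y)$ be a reduced equation of $\Gamma$. The divisor $\Delta$
has normal crossings. Its singular locus $Z$ is the disjoint union of $m$
copies $Z_i$ of $\A^{n-2}$. Its normalization is
$\nu\colon\A^1\times\A^{n-2}\to\Delta$, with coordinates $t,z,\dots$ on
the source. The divisors $\{t=s_i\}$ and $\{t=s_i'\}$ are both identified
with $Z_i$.

The zero set of $u=z-R(t)$ is mapped isomorphically onto $\LL$ by $\nu$.
We put
$$\eta=\dlog u,\qquad\eta_s=\dlog(z-R(s)),\qquad
\varepsilon_s=\varepsilon_{s'}=\dlog(R(s)-R(s')).$$
For $s\in\{s_i,s_i'\}$ we regard $\eta_s$ as a form on $Z_i\setminus\LL$,
extended by zero on the other components. The functions $(z-R(s))/h_i$ and
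$(z-R(s'))/h_i$ differ by $\pm1$, so that
$(\eta_{s'}-\varepsilon_s)(\eta_s-\varepsilon_s)=0$. In other words
\begin{equation}\label{eq:arnold}
\eta_{s'}\,\eta_s=(\eta_{s'}-\eta_s)\,\varepsilon_s.
\end{equation}

Along $\Delta$ we define $\Res$ and $\rho$ with the equation $f$. The two
branches at a node are defined over $K$, so $f=f_sf_{s'}$ in the
henselization of the local ring of the node, where $f_s$ vanishes on the
branch through $t=s$. On this branch
$f_{s'}=\kappa_s(t-s)+O((t-s)^2)$ with $\kappa_s\in K^*$. Along $\{t=s\}$
we define $\Res_s$ and $\rho_s$ with the equation $\kappa_s(t-s)$.

For an affine open set $V\subset\A^n$, let
$$\RR^0(V)=\Omega(V,\Delta\cap V),\quad
\RR^1(V)=\Omega(\nu^{-1}V,\{t\in S\}),\quad
\RR^2(V)=\Omega(Z\cap V).$$
On $\RR^1(V)$ we write $\Res=\sum_s\Res_s$.

\begin{lem}\label{lem:resolution}
The sequence
$$0\to\Omega(V)\to\RR^0(V)\xrightarrow{\Res}\RR^1(V)
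\xrightarrow{\Res}\RR^2(V)\to0$$
is exact, and remains so after reduction. The same holds for
$$0\to\Omega(\A^2)\to\Omega(\A^2,\Gamma)\to\Omega(\A^1,S)\to\Lambda^m\to0.$$
\end{lem}

\begin{proof}
These are global sections of sequences of coherent sheaves on affine
varieties, so exactness can be checked \'etale locally. At a smooth point
of the divisor we have the usual residue sequence. At a double point we
have the tensor product of two one-variable residue resolutions with the
forms in the other variables. Finally, a bounded exact sequence of free
$\Lambda$-modules splits.
\end{proof}

\begin{lem}\label{lem:node}
Assume that $V\cap\LL=\emptyset$, and let $\beta\in\RR^0(V)$ be a $2$-form
with $\Res\beta=\eta$. Then for all $s\in S$ we have
$$\Res_s\rho\beta=\eta_{s'}-\eta_s
\qquad\text{and}\qquad\rho_s\rho\beta=\rho_{s'}\rho\beta.$$
\end{lem}

\begin{proof}
\'Etale locally along the corresponding component $Z_i$, write
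$$\beta=\dlog f_s\cdot\dlog f_{s'}\cdot a+\dlog f_s\cdot b_s
+\dlog f_{s'}\cdot b_{s'}+c$$
with $a,b_s,b_{s'},c$ regular. On the branch $f_s=0$ we have
$\rho(\dlog f_s)=-\dlog f_{s'}$, hence
$$\Res\beta=\dlog f_{s'}\cdot a+b_s,\qquad
\rho\beta=\dlog f_{s'}\cdot(b_{s'}-b_s)+c.$$
By the choice of $\kappa_s$ we have $\rho_s(\dlog f_{s'})=0$. Applying
$\rho_s$ to the first equality gives $b_s|_{Z_i}=\eta_s$, and symmetrically
$b_{s'}|_{Z_i}=\eta_{s'}$. The second equality then gives
$\Res_s\rho\beta=\eta_{s'}-\eta_s$ and $\rho_s\rho\beta=c|_{Z_i}$. The
last expression is the same for $s$ and $s'$.
\end{proof}

\subsection{Forms with prescribed residue}

Assume that $F,G$ generate the ideal of $\LL$ in $\A^n$, and set
$$V_1=\{F\neq0\},\quad V_2=\{G\neq0\},\quad V_{12}=V_1\cap V_2,\quad
\omega=\dlog F\cdot\dlog G.$$

\begin{lem}\label{lem:beta}
There are closed $2$-forms $\beta_1\in\RR^0(V_1)$ and $\beta_2\in\RR^0(V_2)$,
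both with residue $\eta$, such that $\beta_2-\beta_1=\omega$ on $V_{12}$.
\end{lem}

\begin{proof}
By homotopy invariance of Chow groups with coefficients in Milnor
$K$-theory \cite[Proposition 8.6]{Ro}, the sequence
$$K_2^M\big(K(\A^n)\big)\xrightarrow{\ \partial\ }
\bigoplus_{\operatorname{codim}Y=1}K(Y)^*
\xrightarrow{\ \operatorname{div}\ }
\bigoplus_{\operatorname{codim}W=2}\Z$$
is exact in the middle. Here $\partial$ is the tame symbol, normalized by
$\partial_Y\{g,v\}=v|_Y$ when $g$ is a uniformizer and $v$ a unit along $Y$.
We use additive notation, and we set
$[F;G]=\sum_Y(Y,G^{\ord_YF})$, where $Y$ runs over the components of
$\{F=0\}$. Then $\partial\{F,G\}=[F;G]-[G;F]$.

Both $(\Delta,u)$ and $[F;G]$ have divisor $\LL$. So there exists $\xi_1$
with $\partial\xi_1=(\Delta,u)-[F;G]$, and $\xi_2=\xi_1+\{F,G\}$ satisfies
$\partial\xi_2=(\Delta,u)-[G;F]$. For $a=1,2$, let $\beta_a$ be the image
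of $\xi_a$ under $\{g,v\}\mapsto\dlog g\cdot\dlog v$. This is a closed
rational form. At the generic point of each prime divisor $Y$ it has at
most a logarithmic pole, with residue $\dlog\partial_Y\xi_a$. If $Y$ meets
$V_a$, this residue is $\eta$ for $Y=\Delta$ and zero otherwise. So
$\beta_a$ is a section of $\Omega^2_{V_a/\Q}(\log\Delta)$ in codimension
one, hence everywhere since this sheaf is locally free.
\end{proof}

\section{The proof of Theorem \ref{thm1}}\label{sec:proof1}

In this section we assume Theorem~\ref{thm2}, whose proof does not depend
on it.

\begin{defi}\label{def:C}
A pair $(P,Q)$ of polynomials of degree $N$ satisfies \textbf{condition
$(C)$} if it is the normalization of a nodal plane curve with $m\geq 3$
nodes, which can be numbered so that:
\begin{enumerate}
\item $c_{12},c_{23},c_{31}$ are algebraically independent over $\Q$;
\item among the linear forms $\ell_i\colon R\mapsto R(s_i)-R(s_i')$ on
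$\C[t]_{\leq N}$, the first three are independent, and their span contains
none of the others.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:nonzero}
Let $(P,Q)$ satisfy condition $(C)$, and let $K_0$ be the field generated
by its coefficients and by the $s_i,s_i'$. Let $R$ be a polynomial of
degree $N$ whose coefficients are algebraically independent over $K_0$.
Then $\gamma=(P,Q,R)$ is a regular embedding and $w(\gamma)\neq0$.
\end{prop}

\begin{proof}
All the heights $h_i=\ell_i(R)$ are nonzero. So $\gamma$ is a finite
injective immersion, that is, a closed embedding.

Complete $h_1,h_2,h_3$ to a basis of the $K_0$-linear forms in the
coefficients of $R$, and let $K_1$ be generated over $K_0$ by the other
elements of this basis. We may regard $w(\gamma)$ as a rational form on
$\A^3_{K_1}$ with coordinates $h_1,h_2,h_3$. By (2), for $i>3$ the function
$h_i$ does not vanish at the origin. Therefore $h_1h_2h_3\,w(\gamma)$ is
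regular at the origin. Only the triple $\{1,2,3\}$ contributes to its value
there, which is
$$dh_1\,dh_2\,dh_3\,\dlog c_{12}\,\dlog c_{23}\,\dlog c_{31}.$$
This is nonzero by (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\gamma=(P,Q,R)$ be generic of degree $N\geq6$. By
Proposition~\ref{prop:generic} in the annex, $(P,Q)$ satisfies $(C)$. The
$s_i,s_i'$ are algebraic over the field of coefficients of $P$ and $Q$, so
Proposition~\ref{prop:nonzero} applies and $w(\gamma)\neq0$. The embedding
$t\mapsto(t,0,0)$ is regular with no node, so its invariant is zero. By
Theorem~\ref{thm2}, $L\times\C^{n-3}$ is not rectifiable.

Now choose $2^{\aleph_0}$ disjoint subsets of cardinality $3N+3$ in a
transcendence basis of $\C$ over $\Q$, and use each as the set of
coefficients of some $\gamma$. Then $w(\gamma)$ is a nonzero element of the
sixth exterior power of the space spanned by the differentials of these
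coefficients. These forms are therefore pairwise distinct, and we apply
Theorem~\ref{thm2} again.
\end{proof}

\section{Torsion}\label{sec:torsion}

\subsection{Splitting a complex}

In what follows, $[\,,]$ denotes the graded commutator.

\begin{lem}\label{lem:split}
Any $\Lambda$-complex $M$ is a direct sum of subcomplexes $M_0\oplus M_c$,
where $M_0$ is free of rank $\dim H(\overline M)$ and $M_c$ has a
homogeneous basis of the form $(v_\alpha,dv_\alpha)_\alpha$. On $M_c$ there
is an odd $\Lambda$-linear map $H$ with $[d,H]=1$.
\end{lem}

\begin{proof}
Choose a homogeneous basis of $\overline M$ made of pairs
$\bar v_\alpha,d\bar v_\alpha$ and of cycles representing a basis of
$H(\overline M)$. Since $\Lambda^+$ is nilpotent, any homogeneous lift of
this basis is a basis of $M$. Let $M_c$ be spanned by lifts $v_\alpha$ and
by the $dv_\alpha$, and set $H(v_\alpha)=0$, $H(dv_\alpha)=v_\alpha$. If
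$\pi\colon M\to M_c$ is an even $\Lambda$-linear projection, then
$[d,H\pi]$ is a projection onto $M_c$ which commutes with $d$. We take for
$M_0$ its kernel, which is isomorphic to $M/M_c$.
\end{proof}

We extend $d$ to $\Lambda[X]$ and to $\Lambda((X))$ by acting on
coefficients. The lemma holds over $\Lambda((X))$ with the same proof, the
field $K$ being replaced by $K((X))$.

\subsection{Complexes of finite rank}

Let $M$ be a free graded $\Lambda$-module with finite homogeneous basis
$(v_i)$, and let $D$ be a differential making $M[X]$ a complex over
$\Lambda[X]$. For a homogeneous $\Lambda((X))$-linear endomorphism $A$ of
$M((X))$, with $Av_j=\sum_iv_iA_{ij}$, the supertrace is
$\str A=\sum_i(-1)^{|v_i|(|A|+1)}A_{ii}$. It vanishes on graded commutators
of linear maps, and
\begin{equation}\label{eq:str}
\str[D,A]=d(\str A).
\end{equation}
Indeed, this is immediate for the differential that kills all the $v_i$,
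and $D$ differs from it by a linear map.

We say that $(M,D)$ is \textbf{acyclic} if $\overline M\otimes_KK(X)$ has
no cohomology. In this case Lemma~\ref{lem:split} gives an odd linear
endomorphism $H$ of $M((X))$ with $[D,H]=1$. The derivative
$\dot D=\partial D/\partial X$ is linear and satisfies $[D,\dot D]=0$.
We set
$$\theta(M)=\str(H\dot D)\ \in\ (\Lambda/d\Lambda)((X)).$$
This is the logarithmic derivative of a Reidemeister torsion. It does not
depend on $H$: if $H_1$ is another choice, then
$(H-H_1)\dot D=[D,H(H-H_1)\dot D]$, and we apply \eqref{eq:str}.

\begin{lem}\label{lem:finiteadd}
Let $M'$ be a graded direct summand of the $\Lambda$-module $M$ such that
$M'[X]$ is stable under $D$. If two of $M'$, $M$, $M/M'$ are acyclic, then
so is the third, and $\theta(M)=\theta(M')+\theta(M/M')$.
\end{lem}

\begin{proof}
The first assertion follows from the long exact sequence. Identify $M$ with
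$M'\oplus M/M'$, and let $H_0$ be the direct sum of contractions of the two
complexes. Then $[D,H_0]=1+U$, where $U$ commutes with $D$, kills $M'$ and
has image in $M'((X))$. So $H=H_0(1-U)$ satisfies $[D,H]=1$. The map
$H\dot D$ is block triangular, and its diagonal blocks compute $\theta(M')$
and $\theta(M/M')$.
\end{proof}

We denote by $\Sigma M$ the module $M$ with the opposite grading and the
differential $-D$, so that $\theta(\Sigma M)=-\theta(M)$. A
\textbf{morphism} $\Phi\colon M\to M'$ is an even $\Lambda[X]$-linear map
$M[X]\to M'[X]$ commuting with the differentials. Its \textbf{cone} is
$$\Cone(\Phi)=M\oplus\Sigma M',\qquad D(v,v')=(Dv,\Phi v-Dv').$$
Suppose that $M=M'$ has a differential independent of $X$, and that $\Phi$
is invertible over $\Lambda((X))$. Taking $H(v,v')=(\Phi^{-1}v',0)$ gives
\begin{equation}\label{eq:det}
\theta(\Cone(\Phi))=\str(\Phi^{-1}\dot\Phi).
\end{equation}

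\subsection{Twisted complexes}

De Rham complexes have infinite rank, so we must extend the definition.

\begin{defi}
A \textbf{twisted complex} is a finite direct sum
$M=M_1\oplus\dots\oplus M_r$ of perfect $\Lambda$-complexes, called its
\textbf{blocks}, with a differential $D=d+E$ on $M[X]$. Here $d$ is the sum
of the differentials of the blocks, and $E$ is an odd $\Lambda[X]$-linear
map sending each $M_i$ into $\bigoplus_{j>i}M_j[X]$.
\end{defi}

Acyclicity, morphisms and cones are defined as above. The cone of a
morphism of twisted complexes is a twisted complex.

A \textbf{core} of a perfect $\Lambda$-complex is a free subcomplex of
finite rank with free acyclic quotient. By Lemma~\ref{lem:split}, every
finite subset lies in a core. A \textbf{core} of a twisted complex is a sum
$M'=\bigoplus M_i'$ of cores of the blocks such that $M'[X]$ is stable
under $D$. Again every finite subset lies in a core. To see this, choose
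$M_1',M_2',\dots$ in this order, requiring $M_j'$ to contain also the
components in $M_j$ of the coefficients of $Ev$, for $v$ in bases of
$M_1',\dots,M_{j-1}'$.

If $M$ is acyclic, so are its cores. Any two cores are contained in a
third. If $M'\subset M''$ are cores, then $M''/M'$ is filtered by the free
acyclic complexes $M_i''/M_i'$, whose differentials do not depend on $X$.
So $\theta(M')=\theta(M'')$ by Lemma~\ref{lem:finiteadd}. This justifies
the following definition.

\begin{defi}
The \textbf{torsion} $\tau(M)\in\Lambda/d\Lambda$ of an acyclic twisted
complex $M$ is the coefficient of $X^2$ in $\theta(M')$, where $M'$ is any
core of $M$. A twisted complex is \textbf{simple} if it is acyclic with
zero torsion. A morphism is \textbf{simple} if its cone is.
\end{defi}

Splitting a block into a direct sum of two blocks does not change the
torsion, since a core for the finer decomposition is also a core for the
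original one.

\begin{prop}\label{prop:rules}
Let $M$ be a twisted complex.
\begin{enumerate}
\item If $M$ is acyclic and $D$ does not depend on $X$, then $M$ is simple.
\item Let $M'$ be a subcomplex which is a sum of blocks. If two of $M'$,
$M$, $M/M'$ are acyclic, then so is the third, and
$\tau(M)=\tau(M')+\tau(M/M')$.
\item If the source or the target of a simple morphism is acyclic, then
both are, and they have the same torsion.
\item For each $i$, let $b_i$ be a nilpotent even $\Lambda$-linear
endomorphism of $M_i$ commuting with $d$, and set $g=\bigoplus e^{Xb_i}$.
If $M$ is acyclic, replacing $D$ by $gDg^{-1}$ does not change its torsion.
\end{enumerate}
\end{prop}

\begin{proof}
In (1) we have $\dot D=0$. In (2), a core of $M$ induces cores of $M'$ and
$M/M'$, and we use Lemma~\ref{lem:finiteadd}. Assertion (3) is (2) applied
to the cone.

For (4) we show that $g\colon(M,D)\to(M,gDg^{-1})$ is simple. Its cone is
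filtered by the cones of the maps $e^{Xb_i}$, so by (2) we may assume that
there is only one block. Split both the source and the target as
$M_0\oplus M_c$, and let $\iota$ and $\pi$ be the inclusion of $M_0$ and
the projection onto it. In the cone, the copy of $M_c$ in the target is a
subcomplex and the copy in the source is a quotient. By (1) and (2) we can
remove both. What remains is the cone of $\Phi=\pi e^{Xb}\iota$, which is
invertible over $\Lambda[[X]]$ since $\Phi(0)=1$. Writing
$1-\iota\pi=[d,H]$, we get
$$\dot\Phi=\pi e^{Xb}b\iota
=\Phi\cdot\pi b\iota+[d,\pi e^{Xb}Hb\iota].$$
By \eqref{eq:str} and \eqref{eq:det} we have
$\theta(\Cone(\Phi))=\str(\pi b\iota)$. This does not depend on $X$, so its
coefficient of $X^2$ is zero.
\end{proof}

\section{The proof of Theorem \ref{thm2}}\label{sec:proof2}

\subsection{The torsion of a pair of equations}

We keep the notation of section~\ref{sec:forms}. Consider the twisted
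Mayer--Vietoris map
$$\mu\colon\Omega(V_1)\oplus\Omega(V_2)\to\Omega(V_{12}),\qquad
\mu(\alpha_1,\alpha_2)=e^{X\omega}\alpha_1-\alpha_2,$$
and the twisted complex $T(F,G)=\Cone(\mu)$. Its definition involves only
the variety $\A^n_K$ and the functions $F,G$. We prove the following more
precise form of Theorem~\ref{thm2}.

\begin{thm}\label{thm:torsion}
Let $\gamma$ be a regular embedding, and let $F,G$ generate the ideal of
$\LL$. Then $T(F,G)$ is acyclic, and
$$\tau(T(F,G))=-6\,w(\gamma)\quad\text{in }\Lambda/d\Lambda.$$
\end{thm}

\begin{proof}
We construct simple morphisms
$$T(F,G)\longrightarrow\widetilde T\longleftarrow C\longleftarrow M,$$
where $M$ has finite rank, and then we compute the torsion of $M$.

\medskip
\underline{Step 1.} We resolve along the cylinder.

Let $\RR(V)=\RR^0(V)\oplus\RR^1(V)\oplus\RR^2(V)$, with differential
$d+\Res$. By Lemma~\ref{lem:resolution}, the cone of $\Omega(V)\to\RR(V)$
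is acyclic. It does not depend on $X$, so it is simple. The form $\omega$
is closed and regular on $V_{12}$, so the formula for $\mu$ also defines a
morphism $\RR(V_1)\oplus\RR(V_2)\to\RR(V_{12})$. Let $\widetilde T$ be its
cone.

In the cone of the inclusion $T(F,G)\to\widetilde T$, the blocks attached
to $V_{12}$ form a subcomplex. We have just seen that this subcomplex and
the quotient by it are simple. Hence the inclusion is simple.

\medskip
\underline{Step 2.} We eliminate $F$ and $G$.

Consider the three smooth affine varieties
$$Y^0=\A^n\setminus\Delta,\qquad
Y^1=\{t\notin S,\ u\neq0\}\subset\A^1\times\A^{n-2},\qquad
Y^2=Z\setminus\LL.$$
They form a partition of $\A^n\setminus\LL=V_1\cup V_2$, and
\begin{gather*}
Y^0=(\A^2\setminus\Gamma)\times\A^{n-2},\qquad
Y^1\simeq(\A^1\setminus S)\times(\A^1\setminus\{0\})\times\A^{n-3},\\
Y^2=\coprod_i\big(\A^1\setminus\{R(s_i),R(s_i')\}\big)\times\A^{n-3}.
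\end{gather*}
Define perfect subcomplexes $C^j\subset\Omega(Y^j)$ by
$$C^0=\Omega(\A^2,\Gamma),\quad
C^1=\Omega(\A^1,S)\oplus\eta\,\Omega(\A^1,S),\quad
C^2=\Lambda^m\oplus\bigoplus_{s\in S}\eta_s\Lambda.$$
By subsection~\ref{ss:log} and the K\"unneth formula, these inclusions are
quasi-isomorphisms after reduction. On $C=C^0\oplus C^1\oplus C^2$ we put
$D=d+E$, where $E=0$ on $C^2$ and
\begin{align*}
E\alpha&=\Res\alpha+X\,\eta\,\rho\alpha&&\text{for }\alpha\in C^0,\\
E\alpha&=\sum_{s\in S}\big(\Res_s\alpha+X(\eta_{s'}-\eta_s)\,\rho_s\alpha\big)
&&\text{for }\alpha\in C^1.
\end{align*}
For $\alpha\in\Omega(\A^1,S)$ we have
$\Res_s(\eta\alpha)=-\eta_s\Res_s\alpha$ and
$\rho_s(\eta\alpha)=\eta_s\,\rho_s\alpha$. So \eqref{eq:arnold} gives
\begin{equation}\label{eq:E}
E(\eta\alpha)=-\sum_{s\in S}\eta_s
\big(\Res_s\alpha+X\varepsilon_s(\rho_s\alpha-\rho_{s'}\alpha)\big).
\end{equation}
It follows that $E$ does map $C^j$ into $C^{j+1}[X]$.

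Take $\beta_1,\beta_2$ as in Lemma~\ref{lem:beta}. For $a=1,2$ define closed
forms $\beta_a^j\in\RR^j(V_a)$ by
$$\beta_a^0=\beta_a,\qquad\beta_a^1=\rho\beta_a,\qquad
\beta_a^2|_{Z_i}=\rho_{s_i}\rho\beta_a=\rho_{s_i'}\rho\beta_a.$$
The last equality comes from Lemma~\ref{lem:node}. Let
$\Psi_a\colon C[X]\to\RR(V_a)[X]$ be given on $C^j$ by restriction to $V_a$
followed by multiplication by $e^{X\beta_a^j}$. Formula \eqref{eq:exp} and
Lemma~\ref{lem:node} show that $(d+\Res)\Psi_a=\Psi_aD$. As
$(\Psi_1,\Psi_2)$ is injective, we get $D^2=0$, so $C$ is a twisted
complex. Moreover $\beta_2^j-\beta_1^j$ is the restriction of $\omega$,
hence $e^{X\omega}\Psi_1=\Psi_2$ over $V_{12}$. Thus
$\Psi=(\Psi_1,\Psi_2,0)$ is a morphism $C\to\widetilde T$.

Let us check that $\Psi$ is simple. Filter its cone by the index $j$. The
successive quotients are the total complexes of the three sequences
$$C^j\xrightarrow{\ (e^{X\beta_1^j},\ e^{X\beta_2^j})\ }
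\RR^j(V_1)\oplus\RR^j(V_2)\xrightarrow{\ \mu\ }\RR^j(V_{12}).$$
Conjugate by $e^{-X\beta_a^j}$ on $\RR^j(V_a)$ and by $e^{-X\beta_2^j}$ on
$\RR^j(V_{12})$. The maps become $\alpha\mapsto(\alpha,\alpha)$ and
$(\alpha_1,\alpha_2)\mapsto\alpha_1-\alpha_2$, which do not depend on $X$.
The reduction of the resulting sequence maps, by a quasi-isomorphism on
each term, to
$$0\to\overline{\Omega(Y^j)}\to
\overline{\Omega(Y^j\cap V_1)}\oplus\overline{\Omega(Y^j\cap V_2)}\to
\overline{\Omega(Y^j\cap V_{12})}\to0.$$
This sequence is exact, because $Y^j$ is affine and contained in
$V_1\cup V_2$. By Proposition~\ref{prop:rules}\,(1) and (4) the three
quotients are simple, and so is $\Psi$.

\medskip
\underline{Step 3.} We pass to a complex of finite rank.

The inclusion of
$A=\Lambda\oplus\bigoplus_{p\in S}\dlog(t-p)\Lambda$ in $\Omega(\A^1,S)$ is
a quasi-isomorphism after reduction. By \eqref{eq:E},
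$$M'=\eta A\oplus\bigoplus_s\eta_s\Lambda\quad\subset\quad
C'=\eta\,\Omega(\A^1,S)\oplus\bigoplus_s\eta_s\Lambda$$
are subcomplexes of $C$. The cone of $M'\to C'$ is filtered by the cones of
$\eta A\to\eta\,\Omega(\A^1,S)$ and of the identity of
$\bigoplus\eta_s\Lambda$, so it is simple.

Since $E(1)=X\eta$, adding the constants $\Lambda\subset C^0$ gives a
subcomplex $M=\Lambda\oplus M'$ of $C$. The quotient $C/C'$ is the complex
$$\Omega(\A^2,\Gamma)\xrightarrow{\Res}\Omega(\A^1,S)
\xrightarrow{\Res}\Lambda^m,$$
which does not depend on $X$. By Lemma~\ref{lem:resolution} its reduction
computes the de Rham cohomology of $\A^2$, which is $K$. So
$M/M'=\Lambda\to C/C'$ is simple. By Proposition~\ref{prop:rules}\,(2),
the inclusion $M\to C$ is simple.

\medskip
\underline{Step 4.} We compute the torsion of $M$.

The subcomplex $\Lambda\oplus\eta\Lambda$ of $M$ is the cone of
multiplication by $X$ on $\Lambda$. The quotient has a basis made of the
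even closed forms $\eta\dlog(t-p)$ and the odd closed forms $-\eta_s$.
By \eqref{eq:E}, it is the cone of the endomorphism $1+XB$ of $\Lambda^S$,
where
$$B_{sp}=\varepsilon_s\,(\rho_s-\rho_{s'})\dlog(t-p).$$
So $M$ is acyclic, and by \eqref{eq:det}
$$\theta(M)=X^{-1}+\tr\big((1+XB)^{-1}B\big),\qquad\tau(M)=\tr B^3.$$
In the sum $\tr B^3=\sum_{s,p,q}B_{sp}B_{pq}B_{qs}$, a term in which two
indices belong to the same node contains the same $1$-form $\varepsilon$
twice, and vanishes. When $s$ and $p$ belong to different nodes we have
$B_{sp}=\varepsilon_s\dlog\frac{s-p}{s'-p}$. Hence, for $i\neq j$,
$$B_{s_is_j}-B_{s_is_j'}=\dlog h_i\,\dlog c_{ij}.$$
Using $B_{s'p}=-B_{sp}$ to sum over the two parameters of each node, we
obtain
$$\tr B^3=\sum_{i,j,k\ \mathrm{distinct}}
\dlog h_i\,\dlog c_{ij}\,\dlog h_j\,\dlog c_{jk}\,\dlog h_k\,\dlog c_{ki}
=-6\,w(\gamma).$$
The theorem now follows from Proposition~\ref{prop:rules}\,(3).
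\end{proof}

\subsection{Invariance under automorphisms}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\varphi\in\Aut[\C^n]$ map $L_1\times\C^{n-3}$ onto $L_2\times\C^{n-3}$.
By the theorems of Serre and of Murthy and Towber \cite{Se,MT}, the ideal
of a smooth curve in $\C^3$ with trivial canonical bundle is generated by
two elements. Let $F,G$ generate the ideal of $L_2$. (When $L_2$ is a
coordinate axis, no reference is needed.) Then $F\circ\varphi$ and
$G\circ\varphi$ generate the ideal of $L_1\times\C^{n-3}$.

Choose $K$ containing the coefficients of
$\gamma_1,\gamma_2,\varphi^{\pm1},F,G$ and the parameters of the nodes of
both projections. By faithful flatness, the two pairs also generate the
corresponding ideals over $K$. Pulling back forms by $\varphi$ gives an
isomorphism $T(F,G)\to T(F\circ\varphi,G\circ\varphi)$ which respects the
blocks and does not involve $X$. So the two torsions are equal. By
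Theorem~\ref{thm:torsion} we have $w(\gamma_1)-w(\gamma_2)\in d\Lambda$,
and this form is zero by Lemma~\ref{lem:exact}.
\end{proof}

\section{The remaining cases: degree 5 and algebraic coefficients}
\label{sec:remaining}

\subsection{Small degrees}

Let us recall why lines of degree at most $4$ are rectifiable. After a
linear change of coordinates we have $\deg P\leq2$. If $P$ is constant we
apply \cite{AM,Su}, and the case $\deg P=1$ is clear. Otherwise, affine
changes and subtraction of polynomials in $P$ bring us to
$(t^2,t\,q(t^2),t\,r(t^2))$. This map is an embedding only if $q$ and $r$
are coprime, and then a matrix of $\mathrm{SL}(2,\C[x])$ sends it to
$(t^2,t,0)$.

A line of degree $5$ to which this argument does not apply is affinely
equivalent to
$$(t^3+a_1t,\ t^4+a_2t^2+a_3t,\ t^5+a_4t^2+a_5t).$$
This curve is defined over a field of transcendence degree at most $5$,
which carries no nonzero $6$-form. So the bound $N\geq6$ is the limit of
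our method. We do not know whether all lines of degree $5$ are rectifiable.

\subsection{Algebraic coefficients}

For the same reason, $w$ vanishes on embeddings defined over
$\overline\Q$. In particular we do not decide whether Shastri's trefoil
$(t^3-3t,\ t^4-4t^2,\ t^5-10t)$ becomes rectifiable over $\C$, nor whether
all of Abhyankar's curves $(t^{N-2},t^{N-1},t^N+t)$ are rectifiable.

\section*{Annex: genericness of condition $(C)$}

\subsection*{A. Two interpolation lemmas}

\begin{lem}\label{lem:nodal}
A generic pair $(P,Q)$ of degree $N\geq3$ is the normalization of a nodal
plane curve.
\end{lem}

\begin{proof}
By Hermite interpolation, the following conditions on $(P,Q)$ have
codimension $2$, $3$ and $4$ respectively: the derivative vanishes at one
given parameter; two given parameters have the same image and proportional
derivatives; three given parameters have the same image. Letting the
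parameters vary, we get three constructible sets of positive codimension,
defined over $\Q$. A generic pair avoids them. It is thus a finite
immersion whose only multiple points are transverse double points.
\end{proof}

\begin{lem}\label{lem:six}
Let $s_1,s_1',s_2,s_2',s_3,s_3'$ be algebraically independent over $\Q$.
\begin{enumerate}
\item The numbers $c_{12},c_{23},c_{31}$ are algebraically independent.
\item The forms $\ell_1,\ell_2,\ell_3$ are independent on $\C[t]_{\leq4}$.
\item If $p,q$ are distinct from each other and from these six numbers,
then $\ell_1,\ell_2,\ell_3$ and $R\mapsto R(p)-R(q)$ are independent on
$\C[t]_{\leq6}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We must show that the three cross-ratios are independent as functions
of six points. By a homography we may take $s_1=0$ and $s_1'=\infty$. Then
$c_{12}=s_2/s_2'$ and $c_{31}=s_3/s_3'$ are independent. Rescaling
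$(s_3,s_3')$ fixes both of them and moves $c_{23}$.

(2) and (3). On $\C[t]_{\leq r-2}$, the evaluations at the roots of a
squarefree polynomial $W$ of degree $r$ satisfy a single linear relation up
to a scalar. Its coefficient at a root $s$ is $1/W'(s)$. Set
$\Pi=\prod_i(t-s_i)(t-s_i')$. If (2) or (3) fails, we therefore have
$$\Pi'(s_i)U(s_i)+\Pi'(s_i')U(s_i')=0\qquad(i=1,2,3),$$
with $U=1$ or $U=(t-p)(t-q)$. So the matrix with entries
$\Pi'(s_i)s_i^k+\Pi'(s_i')(s_i')^k$, where $1\leq i\leq3$ and
$0\leq k\leq2$, is singular. But its determinant is a nonzero polynomial
with integer coefficients in the six numbers. Indeed, for the pairs
$(0,1)$, $(2,4)$, $(3,5)$ it equals
$$12^3\det\begin{pmatrix}-8&2&2\\-3&-10&-36\\11&53&259\end{pmatrix}
=12^3\cdot6120.$$
This contradicts algebraic independence.
\end{proof}

\subsection*{B. Generic pairs}

\begin{prop}\label{prop:generic}
A generic pair $(P,Q)$ of degree $N\geq6$ satisfies condition $(C)$.
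\end{prop}

\begin{proof}
Any two generic pairs are conjugate under an automorphism of the field
$\C$, and such automorphisms preserve $(C)$. So it is enough to construct
one generic pair satisfying $(C)$.

Take six numbers as in Lemma~\ref{lem:six}, and let $k$ be the field they
generate. By Lemma~\ref{lem:six}\,(2), the common kernel of
$\ell_1,\ell_2,\ell_3$ in $\C[t]_{\leq N}$ has dimension $N-2$ and contains
polynomials of degrees $N$ and $N-1$. Fix a basis of this kernel defined
over $k$. Let $P,Q$ be two elements whose $2(N-2)$ coordinates in this
basis are algebraically independent over $k$.

The span of $P,Q$ contains polynomials of the coprime degrees $N$ and
$N-1$, so $\C(P,Q)=\C(t)$. Hence $(P,Q)$ identifies only finitely many
pairs of distinct parameters, and our six numbers are algebraic over the
field of coefficients of $P$ and $Q$. This field therefore has
transcendence degree $6+2(N-2)=2N+2$, which means that $(P,Q)$ is generic.
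By Lemma~\ref{lem:nodal} its image is nodal, and the pairs $s_i,s_i'$ give
three of the nodes. Condition $(C)$ now follows from Lemma~\ref{lem:six}.
\end{proof}

\subsection*{C. An explicit example}

\begin{exple}\label{ex:explicit}
Let $p_0<\dots<p_{20}$ be the first $21$ primes and set
$a_i=\exp(\sqrt{p_i})$. These numbers are algebraically independent by the
Lindemann--Weierstrass theorem. By Theorem~\ref{thm1}, the sextic
$$t\mapsto\Big(\sum_{i=0}^6a_it^i,\ \sum_{i=0}^6a_{7+i}t^i,\
\sum_{i=0}^6a_{14+i}t^i\Big)$$
is a non-rectifiable line in $\C^3$.
\end{exple}

\end{document}
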